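\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\db}{\bar\partial}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Counting Minimal M\"obius Bands by the Kauffman Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the minimal M\"obius bands spanning a generic knot in the boundary of the four-ball, with signs and graded by the normal Euler number. The count is the linear term of the Kauffman polynomial, up to a fixed factor.
\end{abstract}

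\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper computes a count of the minimal M\"obius bands spanning a knot on the boundary of a convex body in $\R^4$. The count, denoted by $M$, is a Laurent polynomial. Each band enters with the sign given by its Morse index, in the degree given by its normal Euler number. We show that $M$ is a knot invariant and can be read off from the Kauffman polynomial. For generic curves, this produces one-sided solutions of the Plateau problem from a hypothesis on the knot type alone.

\subsection{Counting minimal surfaces which span a knot}

Douglas \cite{Dou} proved that a Jordan curve bounds a minimal M\"obius band if some M\"obius band spans it with less area than every disc. Without such an inequality one turns to Morse theory or degree theory; see \cite{TT, BT, Tro, Whi, JS, HW}. For instance, the minimal discs spanning a generic curve in $\R^n$, $n\geq4$, have signed count one \cite{Tro}. An isotopy invariant count of M\"obius bands in $\R^4$ can only be zero, because all curves there are isotopic to a round circle.

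Fine \cite{Fin} observed that a grading repairs this when the curve is confined to a three-sphere. He proved that the graded count of minimal discs in hyperbolic four-space is an invariant of the knot at infinity. He left open two problems, stated for oriented surfaces. The first is to define the count for surfaces other than discs, whose conformal structures can degenerate. The second is to express the counts by link polynomials. The work of Ekholm--Shende \cite{ES} points to the HOMFLYPT polynomial, and there is numerical evidence for discs \cite{SU}. In string theory, surfaces with crosscaps are associated with the Kauffman polynomial \cite{BFM}.

We solve the one-sided form of both problems for the M\"obius band, in the Euclidean setting of the classical Plateau problem. Write the Kauffman polynomial of a knot $K$, in its Dubrovnik form, as
\[
Y(K)=Y_0(K)+Y_1(K)z+Y_2(K)z^2+\cdots,\qquad Y_j(K)\in\mathbb Z[v,v^{-1}].
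\]
For an immersed minimal surface $u$, let $\ind u$ be its Morse index and let $e(u)$ be its normal Euler number. Conventions are fixed in Section \ref{s2}.

\begin{thm}\label{main}
Let $\Omega\subset\R^4$ be a compact convex body whose boundary is smooth with definite second fundamental form. For an open dense set of smooth knots $\gamma\subset\partial\Omega$, the branched minimal M\"obius bands spanning $\gamma$ are immersed, nondegenerate and finite in number. If such a curve has knot type $K$, then the sum over these bands satisfies
\[
M(\gamma):=\sum_u(-1)^{\ind u}\,v^{e(u)}=(v^{-1}-v)\,Y_1(K).
\]
\end{thm}

\begin{cor}\label{cor}
Suppose $Y_1(K)\neq0$. A generic curve of type $K$ in $\partial\Omega$ bounds at least four minimal M\"obius bands, at least two of them unstable. Every smooth curve of type $K$ in $\partial\Omega$ bounds a branched minimal M\"obius band or a minimal disc with a branch point. For the positive $(2,q)$ torus knot, $q\geq3$,
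\[
M=v^{2q}-\frac{q+1}{2}\,v^{q+1}+\frac{q-1}{2}\,v^{q-1},
\]
so a generic representative bounds at least $q+1$ minimal M\"obius bands.
\end{cor}

The proof needs the corresponding count of discs, which is $Y_0(K)$, and we derive it along the way. We do not treat hyperbolic space or surfaces of negative Euler characteristic.

\subsection{Crosscaps and bands}

A family of minimal M\"obius bands can lose its crosscap. We show that the limit is then a disc with a branch point, in analogy with the constraints on ghost components of holomorphic curves \cite{DW}. Branched surfaces occur in codimension two, as in the index theorem of B\"ohme--Tromba \cite{BT}. Strata of this codimension can be avoided one at a time, with no description of their neighborhoods (cf.\ \cite{TX}). So we never have to glue in a crosscap.

To compute the count we let the knot cross itself. Some surfaces then pinch along a thin band. If the two strands are straight near the crossing, the boundary value problem on the band is linear, and its energy is an explicit series. This leads to a skein relation in which both smoothings of the crossing appear. The unoriented smoothing is a curve which still touches itself. It bounds a different number of discs from the nearby knot, and this difference supplies one of the terms in the Kauffman relation.

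\subsection{Organization}

Section \ref{s2} contains the setting and the results we quote. In Section \ref{s3} we describe limits of minimal surfaces. In Section \ref{s4} we construct local charts, prove transversality and define the counts. In Section \ref{s5} we derive the skein relations and prove Theorem \ref{main}. Appendix \ref{app} shows that no crosscap concentrates at a crossing.

\section{Contours and Minimal Surfaces}\label{s2}

In this section we introduce a class of boundary curves which is closed under smoothing crossings. From now on $\Omega\subset\R^4$ is any compact convex body with smooth boundary. A point of $\partial\Omega$ is \textbf{elliptic} if the second fundamental form is definite there.

\begin{defn}\label{contour}
A \textbf{contour} is a closed curve $\gamma:S^1\to\partial\Omega$ which is a smooth immersion away from finitely many \textbf{corners}, is injective except for finitely many double points called \textbf{vertices}, and satisfies the following conditions.
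\begin{enumerate}
\item $\partial\Omega$ is flat near each corner and each vertex.
\item Near a corner, $\gamma$ consists of two perpendicular segments. Near a vertex, its image consists of two perpendicular segments crossing there, and $\gamma$ runs once through each of the four half-segments.
\item Every circuit in the graph $\gamma(S^1)$ contains an elliptic point.
\end{enumerate}
A \textbf{path of contours} is a smooth family $(\Omega_t,\gamma_t)$ in which neighborhoods of the corners and vertices move by rigid motions.
\end{defn}

The half-segments at a vertex can be paired in three ways. One pairing is \emph{straight} and two \emph{turn}. A \textbf{reconnection} of $\gamma$ is a choice of pairing at each vertex. Its components are again contours. The \emph{oriented smoothing} at a vertex is the pairing, other than that of $\gamma$, which respects the orientation. Knot types and linking numbers of curves which turn at a vertex are computed after pulling the two corners apart in their plane.

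A contour is \textbf{pinched} if it has exactly one vertex, and both the contour and its oriented smoothing turn there.

\begin{defn}\label{crossing}
Let $\gamma_0$ be a contour with a straight vertex. Assume that it has either no other vertex, or one more, at which it and its oriented smoothing turn. Choose coordinates in which the two straight strands are the $x_1$-axis and the $x_2$-axis, and $\Omega=\{x_4\geq0\}$ near the origin. Let $\gamma_\delta$ be obtained by translating the first strand by $\delta e_3$ near the origin, with a cutoff further away. We call this family a \textbf{crossing change}.

For small $\delta\neq0$ we write $\gamma_+$ or $\gamma_-$ for $\gamma_\delta$, according to the sign of the crossing. The oriented smoothing at the origin has two components $\gamma',\gamma''$, with linking number $\ell$. When there is no other vertex, the remaining pairing gives a pinched contour $\gamma^\infty$.
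\end{defn}

\subsection{Minimal surfaces}

A \textbf{minimal surface spanning} $\gamma$ is a continuous map $u:\Sigma\to\R^4$, harmonic and weakly conformal in the interior, with $u|_{\partial\Sigma}=\gamma\circ\varphi$ for a homeomorphism $\varphi$. Here $\Sigma$ is a disc or a M\"obius band with a conformal structure. If $\gamma$ turns at a vertex, we admit only discs. Surfaces which differ by a conformal diffeomorphism are identified. On a M\"obius band, complex-analytic objects are understood as equivariant objects on the orientation cover.

We use the following known results.
\begin{itemize}
\item (Boundary regularity \cite[Chapter 2]{DHT}.) Along a smooth arc of $\gamma$, the map $u$ is smooth up to the boundary. Its derivatives are locally bounded in terms of the arc, the energy and a modulus of continuity.
\item (Allard \cite{All1,All2}.) A stationary integral $2$-varifold in a ball, passing through the center and with area ratio close enough to $1$, is a multiplicity one $C^{1,\alpha}$ graph in a smaller concentric ball, with uniform estimates. The same holds, with a graph with boundary, if the varifold is stationary away from a curve through the center which is $C^2$-close to a diameter, and the area ratio is close enough to $1/2$.
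\item (Ekholm--White--Wienholtz \cite{EWW}.) If a branched minimal surface in $\R^n$, of any topological type, spans a Jordan curve of total curvature less than $4\pi$, then its interior is embedded and has no branch points.
\item (Rad\'o \cite[Section 4.9]{DHS}.) A Jordan curve in $\R^3$ which projects injectively onto a convex plane curve bounds exactly one minimal disc, and this disc is a graph.
\end{itemize}
We also use the first variation formula for a compact piece $S$ with conormal $\nu$,
\begin{equation}\label{area}
2\operatorname{Area}(S)=\int_{\partial S}\langle x-y,\nu\rangle,\qquad y\in\R^4 .
\end{equation}

The \emph{corners} of $\Sigma$ are the preimages under $\varphi$ of the corners of $\gamma$. There we always use a conformal coordinate $\zeta=\xi+i\eta$ with values in a quarter disc.

\begin{lemma}\label{hopf}
A minimal surface spanning a contour is smooth and maps its interior into the interior of $\Omega$. It is an immersion along $\partial\Sigma$, and it is transverse to $\partial\Omega$ except at the corners. Suppose that a corner is at the origin, that its edges $\eta=0$ and $\xi=0$ go to the positive $x_1$- and $x_2$-axes, and that $e_4$ is the inner normal. Then
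\begin{equation}\label{corner}
u=(A\xi,\,A\eta,\,B\xi\eta,\,C\xi\eta)+O(|\zeta|^3),\qquad A,C>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h\geq0$ be the affine function on $\Omega$ defining a supporting hyperplane. A supporting hyperplane through an elliptic point meets $\Omega$ only there, so $h\circ u\not\equiv0$. The maximum principle and the Hopf lemma give the assertions away from the corners.

On the edge $\eta=0$ the components $u_2,u_3,u_4$ vanish, and conformality gives $\partial_\eta u_1=0$. The other edge is similar. So $u$ extends by reflection to a harmonic map on a full disc, with an expansion of the form \eqref{corner}, where $A\geq0$. The leading term of $u_4$ is a multiple of some $\operatorname{Im}\zeta^{2k}$ and is positive on the quadrant. Hence $k=1$ and $C>0$. If $A=0$, the leading coefficient of $\partial u$ is proportional to the nonzero real vector $(0,0,B,C)$. This contradicts $\partial u\cdot\partial u=0$.
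\end{proof}

The tangent planes extend smoothly across branch points, so $u$ has a smooth normal bundle $N$. The second variation of area is
\[
Q(\psi)=\int_\Sigma|(d\psi)^\perp|^2-|(d\psi)^\top|^2,\qquad\psi\in\Gamma(N),\quad\psi|_{\partial\Sigma}=0 .
\]
Let $J$ be the associated Jacobi operator and let $\ind u$ be the index of $Q$. We call $u$ \textbf{regular} if it is immersed and $Q$ is nondegenerate. A contour is regular if all minimal surfaces spanning it are regular.

\subsection{The normal Euler number}

A \emph{framing} of a contour is a continuous unit vector field $f$ along $\gamma$, tangent to $\partial\Omega$ and orthogonal to $\gamma$. Let $u$ be immersed. By Lemma \ref{hopf}, $f^\perp$ is a nowhere zero section of $N|_{\partial\Sigma}$. Let $n(u,f)$ be the signed number of zeros of an extension. The signs use only the orientation of $\R^4$. If $\gamma$ is embedded or pinched, let $\slk(f)$ be the self-linking number of the framed knot in $\partial\Omega$, and put
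\[
e(u)=\slk(f)-n(u,f).
\]
We orient $\partial\Omega$ so that linking numbers agree with intersection numbers in $\Omega$. Then $e=0$ for an embedded disc.

The number $e(u)$ does not depend on $f$. Indeed, the part of $u$ at distance at least $\epsilon$ from $\partial\Omega$ is a properly immersed surface with smooth embedded boundary, the corners being rounded as in \eqref{corner}. The field $f$ induces a framing of this boundary with the same two numbers, and a twist of the framing changes both equally.

\subsection{The Kauffman polynomial}

There is a regular isotopy invariant $\Lambda$ of unoriented link diagrams \cite{Kau} which is $1$ on the round circle, is multiplied by $v^{-1}$ under a positive curl, and satisfies
\[
\Lambda(L_+)-\Lambda(L_-)=z\big(\Lambda(L_0)-\Lambda(L_\infty)\big).
\]
Here $L_0$ is the oriented smoothing when $L_+$ is oriented so that the crossing is positive. The invariant of oriented links is $Y=v^{\mathrm{writhe}}\Lambda$. For a knot it is a polynomial in $z$.

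Both smoothings of a crossing between the components of a two-component link are knots. Comparing with the split link, we get
\[
Y(K'\cup K'')\equiv v^{2\ell}\Big(\frac{v^{-1}-v}{z}+1\Big)Y(K')Y(K'')\pmod z ,
\]
where $\ell$ is the linking number. Now let $K_\pm$ differ at one crossing, with smoothings $K'\cup K''$ and $K^\infty$. The writhes of the two smoothings differ by $4\ell$. Writing $Y_j'=Y_j(K')$ and $Y_j''=Y_j(K'')$, we obtain
\begin{align}
v^{-1}Y_0(K_+)-vY_0(K_-)&=(v^{-1}-v)\,v^{2\ell}\,Y_0'Y_0'',\label{K0}\\
v^{-1}Y_1(K_+)-vY_1(K_-)&=(v^{-1}-v)\,v^{2\ell}(Y_0'Y_1''+Y_1'Y_0'')+v^{2\ell}Y_0'Y_0''-v^{4\ell}Y_0(K^\infty).\label{K1}
\end{align}

\section{Compactness}\label{s3}

In this section we describe the limits of minimal discs and M\"obius bands. We write $\gamma_i\to\gamma$ if the curves have the same corner parameters and converge smoothly on each closed arc between corners. For contours we also require the segments at the corners to have length bounded below.

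\subsection{Nodal limits}

\begin{defn}
A sequence $u_i:\Sigma_i\to\R^4$ \textbf{converges} to $u:\Sigma\to\R^4$, with a finite set of \textbf{nodes} $P\subset\Sigma$, if the following holds. For each small standard neighborhood $U$ of $P$ there are embeddings $\Sigma\setminus U\to\Sigma_i$ under which the conformal structures and the maps converge smoothly. The image of each component of the complement shrinks to a point as $i\to\infty$ and $U$ shrinks to $P$. These components are called \textbf{ghosts}. A ghost which is a disc attached at two boundary nodes is called a \textbf{band}.
\end{defn}

Here $\Sigma$ may be disconnected.

\begin{prop}\label{limit}
Let $u_i$ span contours $\gamma_i\to\gamma$. A subsequence converges to a union of minimal discs and M\"obius bands spanning the components of a reconnection of $\gamma$. At each vertex where the pairing changes there is one ghost, attached at two nodes, which is a band or a M\"obius band. Every other ghost is a M\"obius band attached at one node. If the $\Sigma_i$ are discs, then all components are discs, all ghosts are bands, and each change of pairing is the oriented smoothing.

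The same holds for piecewise smooth Jordan curves $\gamma_i\to\gamma$, with uniform convergence at their corners.
\end{prop}

\begin{proof}
Mark all corner parameters, and three more parameters inside each edge of the graph $\gamma(S^1)$. If there is no vertex, the whole curve is one edge. This gives marked points on $\partial\Sigma_i$. Apply Deligne--Mumford compactness to the complex doubles with their real structures \cite{Sep}. A subsequence degenerates by pinching finitely many disjoint arcs with ends on the boundary, and possibly the core circle.

The maps are bounded, and so are their energies, by \eqref{area}. The curve $\gamma$ is injective on any parameter interval with at most one interior mark. Hence such an interval is short whenever its endpoints have nearby images. The Courant--Lebesgue lemma and the maximum principle now give equicontinuity away from the pinched curves. Boundary regularity, and reflection at the corners, give smooth convergence there.

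A pinched arc has a neighborhood conformal to a long strip without marks. The Courant--Lebesgue lemma gives cross-cuts with short image near both ends. The two sides between them are disjoint parameter intervals whose images have nearly the same endpoints. If they did not shrink to points, their limits would contain a circuit carrying at most two marks. So the strip has small image, by the maximum principle. A neighborhood of a pinched core has small image as well, since it is bounded by one short circle. Thus the limit is continuous at the nodes, and it is harmonic across an interior node.

Let $\Sigma$ be the union of the components on which the limit is not constant. The ghosts consist of the necks and the constant components. A weakly conformal harmonic map which is constant on a boundary arc is constant. Hence $\partial\Sigma$ runs injectively, exactly once, through each piece of $\gamma$, and it traces out a reconnection.

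Let a ghost $G$ be attached at $k(G)$ nodes. Two nodes can occur only over a vertex. If $k(G)=1$, then $G$ has one boundary circle and at most one mark. By stability it is not a disc, so it is a M\"obius band. If the pairing changes at a vertex, then $\partial\Sigma_i$ leads from one node to the other, so there is a single ghost there, with one boundary circle. A ghost with two nodes at an unchanged vertex has two boundary circles, so $\chi(G)\leq0$.

Suppose the pairing changes at $c$ vertices. Then $\Sigma$ has $m\leq c+1$ boundary circles, and
\begin{equation}\label{euler}
1-\chi(\Sigma_i)=(c+1-m)+\big(m-\chi(\Sigma)\big)+\sum_{\text{changed}}\big(1-\chi(G)\big)+\sum_{\text{other}}\big(k(G)-\chi(G)\big).
\end{equation}
Every term on the right is nonnegative, and the left side is $0$ or $1$. This rules out two-node ghosts at unchanged vertices. It also shows that the components of $\Sigma$ are discs, except for at most one M\"obius band. If the $\Sigma_i$ are discs, all terms vanish, and the orientation of $\Sigma_i$ passes to the limit.
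\end{proof}

\subsection{Ruling out ghosts}

\begin{prop}\label{ghost}
Suppose a ghost is attached at a single node $p$, which is an interior point, a smooth boundary point, or a corner of a contour. Then $u$ is not an immersion at $p$. In particular, for contours, $p$ is an interior branch point.
\end{prop}

\begin{proof}
Suppose $u$ is an immersion at $p$. For small $r$, the component of $u^{-1}(B_r(u(p)))$ containing $p$ has area $(\Theta+o(1))\pi r^2$, where $\Theta=1,\frac12,\frac14$ in the three cases. Let $S_i\subset\Sigma_i$ be the corresponding region, including the ghost. Its area converges to the same number, by \eqref{area}. In the corner case we add the three images of $S_i$ under the half-turns about the two edges and their composition. This gives a stationary varifold with area ratio close to $1$.

By Allard's theorems, $u_i(S_i)$ is a multiplicity one graph in a ball about $u(p)$ of radius independent of $i$. So $u_i$ maps the interior of the ghost injectively into a disc. This is impossible for a M\"obius band.
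\end{proof}

The next lemma uses a cone as a barrier, following Hildebrandt \cite{Hil}. Put
\begin{equation}\label{q}
q(x)=2x_1x_2-x_3^2-x_4^2 .
\end{equation}
Its Hessian has eigenvalues $2,-2,-2,-2$, so $q$ is superharmonic on every minimal surface.

\begin{lemma}\label{cone}
Suppose that near a vertex of $\gamma$ all the $\gamma_i$ agree with $\gamma$, up to rigid motions. Then the pairing at this vertex does not change into a turning one in the limit.
\end{lemma}

\begin{proof}
Suppose it does. Choose coordinates so that the two corners of the limit occupy the quadrants $x_1x_2>0$. Let $S_i$ be the region containing the ghost and cut off by the arcs $|\zeta|=r$ about these corners. Fix $r$ small. By \eqref{corner} and smooth convergence on the arcs, $q\circ u_i\geq0$ on the arcs for large $i$. The rest of $\partial S_i$ goes to the axes, where $q=0$. Hence $q\circ u_i\geq0$ on $S_i$.

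If $\gamma_i$ turns at the vertex, then $u_i$ is tangent to a quadrant $x_1x_2<0$ there. If it is straight, then $u_i$ has a tangent direction $(0,a,b,c)$ with $c>0$ at the origin. In both cases $q\circ u_i$ takes negative values on $S_i$, a contradiction.
\end{proof}

\begin{prop}\label{noMob}
Let $\gamma_\delta$ be a crossing change, and let $\gamma_i=\gamma_{\delta_i}$ with $0\neq\delta_i\to0$. If the pairing changes at the origin, then the ghost there is a band.
\end{prop}

\begin{proof}
This is proved in Appendix \ref{app}.
\end{proof}

\section{Local Charts and the Counts}\label{s4}

In this section we present the minimal surfaces near a given one as the critical points of a smooth function, and we define the counts.

\subsection{Stabilizing the domain}\label{chart}

Let $u_0:\Sigma\to\R^4$ be a minimal surface spanning a contour, or a union of two such surfaces. We remove the automorphisms by codimension two constraints, as is usual for holomorphic curves \cite{FO}. Choose interior immersed points $p_j$, at least two on each component. Let $\rho_j$ be a radial bump function of integral one in a small conformal disc about $p_j$.

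Choose a Teichm\"uller slice for $\Sigma$ with the $p_j$ and the corners marked, parametrized by $\tau$. We let it vary the conformal structure only away from the boundary, the branch points and the supports of the $\rho_j$. Let $\mu(\dot\tau)$ be the corresponding Beltrami differentials. The slice property says that
\begin{equation}\label{slice}
(X,\dot\tau)\longmapsto\db X-\mu(\dot\tau)
\end{equation}
is an isomorphism, where $X$ ranges over the vector fields tangent to $\partial\Sigma$ with $X(p_j)=0$. It remains an isomorphism if $X(p_j)=0$ is replaced by $\int\rho_j\,du_0(X)\in N_{p_j}$. Indeed the index is unchanged, and on the kernel the two conditions agree by the mean value property.

Let $V^r$ be the space of $w\in W^{1,r}(\Sigma,\R^4)$ which are tangent to the contour along $\partial\Sigma$ and satisfy $\int\rho_jw\in N_{p_j}$. Let $\gamma_t$ be a smooth deformation of the contour, rigid near the corners. Choose a smooth family of local diffeomorphisms $\Psi_t(p,\cdot)$ of $\R^4$, $p\in\Sigma$, with
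\[
\Psi_0(p,w)=u_0(p)+w+O(|w|^2),
\]
which for $p\in\partial\Sigma$ carry the tangent line of $\gamma_0$ into $\gamma_t$ (with the segments prolonged past the corners). We take $\Psi_t=u_0+w$ on the supports of the $\rho_j$, and a rigid motion of this near the corners.

Let $E_t(w,\tau)$ be the Dirichlet energy of $u=\Psi_t(\cdot,w)$, for small $w\in V^4$. Its gradient is a smooth map into the dual of $V^{4/3}\times\{\dot\tau\}$. The linearization of the gradient at $(0,0)$ is the Dirichlet form plus a compact operator. In a frame adapted to the contour, the boundary conditions are Dirichlet or Neumann on each component, and the corners are removed by reflection. So the linearization is Fredholm of index zero, and the Hessian has finite Morse index.

A critical point is smooth. It satisfies $\Delta u=\sum\rho_j\lambda_j$, with multipliers $\lambda_j$ orthogonal to $N_{p_j}$, and its normal derivative is orthogonal to the contour. Hence its Hopf differential $\Phi=\partial u\cdot\partial u$ satisfies
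\begin{equation}\label{Phi}
\db\Phi=\tfrac12\sum_j\rho_j\,\lambda_j\cdot\partial u,\qquad\Phi\text{ is real on }\partial\Sigma,\qquad\operatorname{Re}\int\Phi\,\mu(\dot\tau)=0\ \text{ for all }\dot\tau .
\end{equation}

\begin{lemma}\label{mult}
For $u=u_0$, the only smooth solution $(\Phi,\lambda)$ of \eqref{Phi} is zero.
\end{lemma}

\begin{proof}
By \eqref{slice} there is a vector field $X$, tangent to $\partial\Sigma$, with arbitrary values at the $p_j$ and with $\db X=\mu(\dot\tau)$ for some $\dot\tau$. It is holomorphic on the supports of the $\rho_j$. Stokes' theorem and the mean value property turn $\operatorname{Re}\int\Phi\,\db X=0$ into $\sum_j\langle\lambda_j,du_0(X(p_j))\rangle=0$. So $\lambda=0$. Then $\Phi$ is holomorphic and annihilates the image of \eqref{slice}, hence it vanishes.
\end{proof}

\begin{lemma}\label{crit}
For small $t$, the critical points of $E_t$ near $(0,0)$ correspond bijectively to the minimal surfaces near $u_0$ which span $\gamma_t$. If $u_0$ is immersed, the Hessian of $E_0$ at $(0,0)$ has the same index and nullity as $Q$.
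\end{lemma}

\begin{proof}
Suppose a sequence of critical points tending to $(0,0)$ has $(\Phi,\lambda)\neq0$. Divide by $\sup|\Phi|+|\lambda|$. Elliptic estimates give a nonzero limit, contrary to Lemma \ref{mult}. So nearby critical points are harmonic and conformal. They have no boundary branch points, by the Hopf lemma as in Lemma \ref{hopf}, so they parametrize $\gamma_t$ homeomorphically.

Conversely, a nearby minimal surface meets each plane $u_0(p_j)+N_{p_j}$ at a unique point near $p_j$. Marking these points determines $\tau$ and an identification of its domain with $\Sigma$. The constraints hold by the mean value property.

If $u_0$ is immersed, write $w=\psi+du_0(X)$ with $\psi$ normal. Energy minus area is the integral of a function which vanishes to second order on conformal maps. As in \cite{EM}, the Hessian is therefore $Q(\psi)+\|\beta\|^2$, for a suitable $L^2$ norm. Here $\beta$ is the first order failure of conformality. It equals $\db X-\mu(\dot\tau)$ plus a term of order zero in $\psi$. By \eqref{slice}, the map $(w,\dot\tau)\mapsto(\psi,\beta)$ is an isomorphism.
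\end{proof}

\subsection{Transversality on the branched strata}

Fix a smooth open arc $I$ of a contour, away from the corners and vertices. Let $\mathcal P$ be a separable Banach space of smooth vector fields along $\gamma$, tangent to $\partial\Omega$ and supported in $\bar I$, which is $L^2$-dense among such fields. Its small elements define perturbations $\gamma_t$ of $\gamma$ inside $\partial\Omega$.

Let $u_0$ span $\gamma$, with branch points $y_l$ at which $\partial u_0$ vanishes to order $m_l$. Put $b=\sum m_l$. Let $\mathcal K$ be the kernel of the linearization of $\nabla E_t=0$ in all the variables $(w,\tau,t)$. The \emph{stratum} of $u_0$ is defined by adding variable points $y_l$ and requiring $\partial u$ to vanish there to order $m_l$. Let $\mathcal K'$ be the kernel of the linearization of this enlarged system.

\begin{lemma}\label{index}
The projection $\mathcal K\to\mathcal P$ has index $2b$. The projection $\mathcal K'\to\mathcal P$ has index at most $-2b$.
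\end{lemma}

\begin{proof}
\step{Step One. Jacobi fields.} Let $\mathcal J$ be the space of pairs $(\psi,\dot t)$ with $J\psi=0$ and $\psi|_{\partial\Sigma}=\dot t^{\perp}$. By Lemma \ref{hopf}, the sections $\dot t^\perp$ are dense among the sections of $N|_I$. The projection $\mathcal J\to\mathcal P$ has kernel $\ker Q$. Its image is the annihilator of the normal derivatives on $I$ of the elements of $\ker Q$. By unique continuation it has index zero.

Elements of $\mathcal J$ realize all finite jets at the $y_l$ of local solutions of $J\psi=0$. To see this, let a distribution $T$ supported at the $y_l$ annihilate $\mathcal J$. It annihilates $\ker Q$, so $T=J\phi$ for a distribution $\phi$ vanishing on $\partial\Sigma$. By Green's formula, after adding an element of $\ker Q$, the normal derivative of $\phi$ vanishes on $I$. Then $\phi$ is supported at the $y_l$, so $T$ annihilates all local solutions.

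\step{Step Two. The space $\mathcal K$.} Apply Lemma \ref{mult} to the derivative of $(\Phi,\lambda)$. It shows that $\mathcal K$ consists of the variations $\dot u$ which satisfy the constraints and the boundary condition, and are harmonic and conformal to first order. Write $\dot u=\psi+\theta$ with $\theta$ tangential. The equations say that $J\psi=0$ and that $(\theta,\dot\tau)$ solves a Cauchy--Riemann equation whose right side is of order zero in $\psi$.

The operator in this equation is \eqref{slice}, twisted by the divisor $\sum m_ly_l$. It has real index $2b$. An element of its kernel whose $(m_l-1)$-jets vanish at the $y_l$ lies in the kernel of \eqref{slice}, so it is zero. Hence the operator is onto, and its kernel maps isomorphically to the $2b$-dimensional space of these holomorphic jets. So $\mathcal K\to\mathcal J$ is onto with kernel of dimension $2b$. This proves the first assertion.

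\step{Step Three. The space $\mathcal K'$.} In a coordinate $\zeta$ centered at $y_l$, the extra linearized equation is $\partial\dot u+\dot y_l\,\partial^2u_0=O(|\zeta|^{m_l})$. It determines $\dot y_l$, and it implies
\begin{equation}\label{jets}
\big(\partial^k\dot u(y_l)\big)^\perp=0\quad\text{in }N_{y_l}\otimes\mathbb C,\qquad1\leq k\leq m_l .
\end{equation}
It remains to show that these $4b$ real conditions are independent on $\mathcal K$.

Fix $l$, $k$ and $a\in N_{y_l}\otimes\mathbb C$. Since the principal part of $J$ is the Laplacian, there is a local solution $\operatorname{Re}(a\zeta^k)+O(|\zeta|^{k+1})$. By Step One, some $\psi$ in $\mathcal J$ has this expansion at $y_l$ and vanishes to high order at the other branch points. Choose $\theta$ so that its holomorphic jets in Step Two vanish. The Cauchy--Riemann equation gives $\theta=O(|\zeta|^k)$ at $y_l$, so the component of $\theta$ in the fixed plane $N_{y_l}$ is $O(|\zeta|^{k+1})$. Thus the left side of \eqref{jets} is $k!\,a/2$ for this $l$ and $k$. It vanishes for smaller $k$, and in the same way at the other branch points. The system is triangular.
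\end{proof}

\begin{prop}\label{generic}
A residual set of small perturbations in $\mathcal P$ gives regular contours. A path between regular contours can be perturbed, with fixed ends, so that no minimal surface along it is branched and these surfaces form a transversely cut out one-manifold.
\end{prop}

\begin{proof}
The index of $\mathcal K\to\mathcal P$ is the dimension of the cokernel of the full linearization. So the immersed surfaces form a Banach manifold, whose projection to $\mathcal P$ has index zero. By Lemma \ref{crit}, its regular points are the regular surfaces.

Near a branched surface, the implicit function theorem places its stratum inside a submanifold with tangent space $\mathcal K'$. The projection of this submanifold to $\mathcal P$ has index at most $-2$. By separability, countably many such submanifolds cover all branched surfaces. The first assertion follows from the Sard--Smale theorem. For a path we use time-dependent perturbations vanishing at the ends. All indices increase by one, and the same theorem applies.
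\end{proof}

\subsection{The counts and their invariance}

\begin{thm}\label{inv}
Regular contours are open and dense among smooth knots in $\partial\Omega$ which contain an elliptic point. For a regular embedded or pinched contour the sum
\[
D(\gamma)=\sum_{\text{discs }u}(-1)^{\ind u}v^{e(u)}
\]
is finite. For a regular embedded contour, so is the sum $M(\gamma)$ over M\"obius bands. Each sum takes the same value at the two regular ends of a path.
\end{thm}

\begin{proof}
Let $\gamma_i\to\gamma$, where these contours are all embedded or all pinched, and suppose that no surface spanning $\gamma$ is branched. By Propositions \ref{limit} and \ref{ghost} and Lemma \ref{cone}, surfaces spanning $\gamma_i$ subconverge without ghosts. With Lemma \ref{crit} this gives finiteness and openness. It also shows that the one-manifold of Proposition \ref{generic} is compact. The number $e$ is locally constant on it.

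We orient it as in \cite{Tro,Whi}. Near any point, split off a finite-dimensional space with a complement on which the Hessian is positive definite, and solve the equation in the complement. This reduces $E_t$ to a family of functions of finitely many variables, with the same critical points and indices. The zero set of their gradients has a standard orientation, which equals $(-1)^{\ind u}dt$ at regular surfaces. It is unchanged when the finite-dimensional space is enlarged. So we have an oriented cobordism.
\end{proof}

For an embedded or pinched contour which is not regular, we define the counts by any small regular perturbation.

\section{Skein Relations and the Kauffman Polynomial}\label{s5}

In this section we compute the counts. Fix a crossing change. By Proposition \ref{generic}, applied with one arc on each of $\gamma'$ and $\gamma''$, we may assume that $\gamma_0$, $\gamma'$, $\gamma''$ and (when defined) $\gamma^\infty$ are all regular.

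\subsection{Attaching a band}

Let $u_0:\Sigma\to\R^4$ be either a pair of minimal surfaces spanning $\gamma'$ and $\gamma''$, at most one of them a M\"obius band, or a disc spanning $\gamma^\infty$. It has two corners at the origin. The index of a pair is the sum of the two indices.

\begin{prop}\label{glue}
For small $\delta\neq0$ there is a regular minimal surface $u_\delta$ spanning $\gamma_\delta$, with $\ind u_\delta=\ind u_0$. As $\delta\to0$ it converges to $u_0$, and the only ghost is a band at the origin. Any sequence of surfaces spanning $\gamma_{\delta_i}$ which converges in this way equals $u_{\delta_i}$ for large $i$.
\end{prop}

\begin{proof}
\step{Step One. The energy of the band.} After reflecting $x_2$ if necessary, the two corners occupy the first and third quadrants. Choose coordinates $\zeta_1,\zeta_2$ on small neighborhoods $C_1,C_2$ of the corners, identifying them with unit quarter discs, so that the real axes go to the $x_1$-axis. Identify the $(x_1,x_2)$-plane with $\mathbb C$. By \eqref{corner},
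\[
u_0=A_1\zeta_1+O(|\zeta_1|^2),\qquad u_0=-A_2\zeta_2+O(|\zeta_2|^2),\qquad A_1,A_2>0 .
\]
For $\sigma=e^{-L}$, form $\Sigma_\sigma$ by replacing $C_1\cup C_2$ with the strip $[0,L]\times[0,\pi/2]$, where $\zeta_1=e^{-s+i\vartheta}$ and $\zeta_2=e^{s-L+i\vartheta}$. Take the data of Section \ref{chart} away from $C_1\cup C_2$. Then $(\tau,\sigma)$ are the usual plumbing coordinates on the moduli space of marked surfaces.

A map on the strip with its sides on the two lines of $\gamma_\delta$ has the form
\[
\delta(1-2\vartheta/\pi)e_3+g,\qquad g(s,0)\in\R e_1,\quad g(s,\pi/2)\in\R e_2 .
\]
Its energy is $\delta^2L/\pi$ plus the energy of $g$. With these boundary conditions, $-\partial_\vartheta^2$ has eigenvalues $k^2$, $k\geq1$. The eigenfunctions are $e_1\cos k\vartheta$ and $e_2\sin k\vartheta$ for odd $k$, and $e_3\sin k\vartheta$ and $e_4\sin k\vartheta$ for even $k$.

Let $a_k,b_k$ be the components, in the $k$-th eigenspace, of the values of $g$ at the two ends. The least energy of $g$ with these values is
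\[
\sum_k\frac k2\Big((\|a_k\|^2+\|b_k\|^2)\coth kL-\frac{2\langle a_k,b_k\rangle}{\sinh kL}\Big).
\]
This equals the least energy of an extension over $C_1\cup C_2$, plus
\[
R(a,b,\sigma)=\sum_{k\geq1}k\,\frac{\sigma^{2k}(\|a_k\|^2+\|b_k\|^2)-2\sigma^k\langle a_k,b_k\rangle}{1-\sigma^{2k}} .
\]
The function $R$ is smooth on $L^2\times L^2\times(-1,1)$.

\step{Step Two. The critical point.} Outside $C_1\cup C_2$ choose $\Psi_\delta$ as in Section \ref{chart}, equal to $u_0+w+\delta(1-2\vartheta/\pi)e_3$ along the arcs $|\zeta_j|=1$. Let $a,b$ be the values of $u_0+w$ on these arcs. Write $\mathcal E$ for the Dirichlet energy, and put
\begin{align*}
G(w,\tau,\sigma,\delta)&=\mathcal E\big(\Psi_\delta(\cdot,w);\Sigma\setminus(C_1\cup C_2)\big)+\mathcal E(u_0+w;C_1\cup C_2)+R(a,b,\sigma),\\
F&=G-\frac{\delta^2}{\pi}\log\sigma .
\end{align*}
Minimize $F$ over the values of $w$ inside $C_1\cup C_2$, and minimize the energy on $\Sigma_\sigma$ over the values inside the strip. Both are positive definite quadratic problems, and by Step One they give the same function of the remaining variables. So $F$ and the constrained energy on the family $\Sigma_\sigma$ have the same critical points, indices and nullities.

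The function $G$ is smooth across $\sigma=0$. At $\sigma=\delta=0$ it is the function $E_0$ for $u_0$, which has a nondegenerate critical point at $(0,0)$. Hence for small $(\sigma,\delta)$ it has a unique nearby critical point in $(w,\tau)$, of index $\ind u_0$. The critical value $h(\sigma,\delta)$ is smooth, and
\[
\partial_\sigma h(0,0)=-2\langle a_1,b_1\rangle=\pi A_1A_2>0 .
\]
The remaining equation is $\sigma\,\partial_\sigma h=\delta^2/\pi$. It has exactly one small solution, which is positive. There the second derivative of $h-\frac{\delta^2}{\pi}\log\sigma$ is $\partial_\sigma^2h+\sigma^{-1}\partial_\sigma h>0$. So $F$ has exactly one critical point near $(0,0,0)$ with $\sigma>0$. It is nondegenerate of index $\ind u_0$. Let $u_\delta$ be the corresponding map on $\Sigma_\sigma$.

\step{Step Three. Conformality.} The Hopf differential of $u_\delta$ satisfies \eqref{Phi}. By reflection, on the strip it has the form
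\[
\Phi=\sum_{k\in2\mathbb Z}c_k\zeta_1^k\,(d\zeta_1/\zeta_1)^2,\qquad c_k\in\R .
\]
Criticality in $\sigma$ says $c_0=0$. Suppose $(\Phi,\lambda)\neq0$ along a sequence $\delta\to0$. Divide by $|\lambda|$ plus the supremum of $|\Phi|$ outside the strip. The bound at the other end of the strip gives $c_{-k}=O(\sigma^k)$ for $k>0$. So a subsequence converges to a nonzero solution of \eqref{Phi} for $u_0$, which is smooth at the first corner and likewise at the second. This contradicts Lemma \ref{mult}. As in Lemma \ref{crit}, $u_\delta$ is a minimal surface spanning $\gamma_\delta$.

\step{Step Four. Regularity and uniqueness.} Fix a small $r$, and let $S_\delta$ be the component of $u_\delta^{-1}(B_r(0))$ containing the band. Its boundary consists of two segments and two arcs close to quarter circles, meeting at nearly right angles. The total curvature is close to $3\pi$. By \cite{EWW}, $S_\delta$ is an embedded disc without branch points. Outside $S_\delta$ the map is immersed because $u_0$ is. The second part of Lemma \ref{crit}, applied with the slice $(\tau,\sigma)$, shows that $u_\delta$ is regular of index $\ind u_0$.

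Finally, consider a sequence converging to $u_0$ with a single band. Mark its intersections with the planes $u_0(p_j)+N_{p_j}$. The marked domains have plumbing coordinates tending to zero, and the maps converge smoothly outside the strip. So they give critical points of $F$ tending to $(0,0,0)$, and Step Two applies.
\end{proof}

Choose a framing $f$ of $\gamma_0$ equal to $e_3$ near the origin. It induces framings of $\gamma_\pm$, $\gamma'$, $\gamma''$ and $\gamma^\infty$, all denoted by $f$.

\begin{lemma}\label{twist}
For $\gamma_\delta=\gamma_\pm$, the difference $n(u_\delta,f)-n(u_0,f)$ is $\pm1$ if $u_0$ spans $\gamma'\cup\gamma''$, and $\mp1$ if $u_0$ spans $\gamma^\infty$.
\end{lemma}

\begin{proof}
The field $e_3^\perp$ has no zeros near the two corners of $u_0$, and outside $S_\delta$ the normal bundles converge. So the difference is the relative Euler number of $e_3^\perp$ on $S_\delta$. This is a properly embedded disc in the half-ball $\Omega\cap B_r(0)$. Hence the number equals the self-linking of $\partial S_\delta$, framed by $e_3$, in the boundary of the half-ball.

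The curve $\partial S_\delta$ lies close to the flat face. Seen from the direction $e_3$, it is a figure eight with one crossing. Its self-linking is the sign of this crossing when the strands are oriented as $\partial S_\delta$. For the oriented smoothing these orientations agree with those of $\gamma_\delta$, up to reversing both. For $\gamma^\infty$ exactly one is reversed.
\end{proof}

\subsection{The skein relations}

\begin{prop}\label{skein}
For every crossing change,
\begin{equation}\label{SD}
v^{-1}D(\gamma_+)-vD(\gamma_-)=(v^{-1}-v)\,v^{2\ell}D(\gamma')D(\gamma'').
\end{equation}
If $\gamma_\pm$ are embedded, then also
\begin{multline}\label{SM}
v^{-1}M(\gamma_+)-vM(\gamma_-)\\
=(v^{-1}-v)\Big[v^{2\ell}\big(D(\gamma')M(\gamma'')+M(\gamma')D(\gamma'')\big)-v^{4\ell}D(\gamma^\infty)\Big].
\end{multline}
\end{prop}

\begin{proof}
Only finitely many surfaces span $\gamma_0$, by Lemma \ref{cone} and the argument of Theorem \ref{inv}. Consider a limit of surfaces spanning $\gamma_\delta$ as $\delta\to0$. The pairing at a turning vertex does not change, by Lemma \ref{cone}. No ghost is a M\"obius band, by Propositions \ref{ghost} and \ref{noMob}. By \eqref{euler} the limit is therefore one of the following.
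\begin{enumerate}
\item A surface of the same type spanning $\gamma_0$, with no ghost.
\item A pair spanning $\gamma'\cup\gamma''$, with one band. For discs the pair consists of two discs. For M\"obius bands it consists of a disc and a M\"obius band.
\item For M\"obius bands only, a disc spanning $\gamma^\infty$, with one band.
\end{enumerate}
For each small $\delta\neq0$, each of these gives exactly one surface, regular and of the same index. This follows from the implicit function theorem in case (1), and from Proposition \ref{glue} otherwise.

Let $s',s''$ be the self-linking numbers of $f$ on $\gamma',\gamma''$, and put $s_0=s'+s''+2\ell$. Counting crossings in a diagram shows that $\slk(f)$ is $s_0\pm1$ on $\gamma_\pm$ and $s_0-4\ell$ on $\gamma^\infty$. By Lemma \ref{twist}, the normal Euler number of the surface spanning $\gamma_\pm$ is, in the three cases,
\[
s_0-n(u_0,f)\pm1,\qquad e(u')+e(u'')+2\ell,\qquad e(u_0)+4\ell\pm2 ,
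\]
where $u',u''$ are the members of the pair. Case (1) cancels from the left sides of \eqref{SD} and \eqref{SM}. The other cases give the right sides.
\end{proof}

\subsection{Standard contours}

Fix a smooth convex body $\Omega_*$, invariant under $O(3)$ acting on $x_1,x_2,x_3$. Assume that its boundary contains a closed flat ball $B\subset\{x_4=0\}$ centered at the origin and is elliptic elsewhere.

\begin{lemma}\label{connect}
Two embedded contours in $\partial\Omega_*$ with the same number of corners are related by paths and crossing changes. So are two pinched contours with the same numbers of corners on their two loops.
\end{lemma}

\begin{proof}
The corners and the vertex lie in the interior of $B$. By an ambient isotopy supported there, rigid near these points, we make the two contours agree near them, in the same cyclic order. The complement of these points in $\partial\Omega_*\cong S^3$ is simply connected. So the remaining arcs are homotopic relative to their ends. A generic homotopy is an isotopy except for finitely many transverse crossings.

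On each loop choose a point moving with the homotopy, which lies outside $B$ at the start and at the end. The space of positions of these points is simply connected. By isotopy extension we can therefore modify the homotopy so that they stay outside $B$ throughout.

At each crossing time choose an ambient isotopy, fixed near the corners, the vertex and the chosen points. We choose it to move the crossing into the interior of $B$, make its strands straight and perpendicular, and pull a point of each edge out of $B$. We apply it just before the crossing and undo it just after. The crossing is then as in Definition \ref{crossing}.
\end{proof}

\begin{lemma}\label{base}
For any number of corners there is an unknotted embedded contour in $\partial\Omega_*$ with $D=1$ and $M=0$. For any numbers of corners on the two loops there is a pinched contour in the two-sphere $\partial\Omega_*\cap\{x_3=0\}$ with $D=0$.
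\end{lemma}

\begin{proof}
Start with the convex plane curve $\partial\Omega_*\cap\{x_2=x_3=0\}$. Inside $B$, replace it by a graph $x_2=g(x_1)$ with the required corners, at which the slopes are $\pm1$. The result $\gamma$ lies in $\{x_3=0\}$ and projects injectively along $e_2$ onto the convex curve. Let $\Gamma$ be Rad\'o's graph.

Any minimal surface $u$ spanning $\gamma$ lies in $\{x_3=0\}$, and its interior projects into the open convex domain. If $u$ is not contained in $\Gamma$, it touches a nontrivial $e_2$-translate of $\Gamma$ from one side, at an interior point. The signed distance $d$ to this translate satisfies $|\Delta(d\circ u)|\leq C(|d\circ u|+|\nabla(d\circ u)|)$ locally, also at branch points. The strong maximum principle then puts $u$ inside the translate, which contradicts the boundary values. So $u$ maps weakly conformally into the oriented surface $\Gamma$, and its domain is orientable. Hence $\Gamma$ is the only minimal surface spanning $\gamma$.

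Let $\mathbf n$ be the unit normal of $\Gamma$ in $\{x_3=0\}$. The Jacobi field $\langle\mathbf n,e_2\rangle$ has no interior zeros. It is also nonzero at smooth boundary points, since $e_2$ is tangent to $\partial\Omega_*$ there and $\Gamma$ is transverse. So $Q$ is positive definite on multiples of $\mathbf n$. On multiples of $e_3$ it is the Dirichlet integral, and there are no mixed terms. Thus $\Gamma$ is regular of index zero. It is embedded, so $e=0$.

For the second assertion take two simple loops in $\partial\Omega_*\cap\{x_3=0\}$, over the first and third quadrants, which meet at the origin along the axes. We can keep them in the cone $q\geq0$ of \eqref{q} and let each pass slightly beyond $B$. Join them so that the contour turns in the second and fourth quadrants. A spanning disc would lie in $q\geq0$ by the maximum principle, whereas $q<0$ somewhere near its corners at the origin. So there is none.
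\end{proof}

\subsection{Proof of the main theorem}

For an oriented link $L$ with components $K_a$ and total linking number $\operatorname{lk}L$, put $y(L)=v^{2\operatorname{lk}L}\prod_aY_0(K_a)$. By \eqref{K0},
\begin{equation}\label{y}
v^{-1}y(L_+)-vy(L_-)=\begin{cases}(v^{-1}-v)\,y(L_0)&\text{at a self-crossing of a component,}\\0&\text{at a crossing of two components.}\end{cases}
\end{equation}
For an embedded contour define
\[
D^*(\gamma)=Y_0(\gamma),\qquad M^*(\gamma)=(v^{-1}-v)Y_1(\gamma).
\]
For a pinched contour with oriented smoothing $\gamma^\flat$ define
\[
D^*(\gamma)=y(\gamma)-y(\gamma^\flat).
\]

\begin{lemma}\label{model}
The functions $D^*$ and $M^*$ satisfy \eqref{SD} and \eqref{SM}. They agree with $D$ and $M$ on the contours of Lemma \ref{base}.
\end{lemma}

\begin{proof}
For embedded contours \eqref{SD} is \eqref{K0}. Suppose $\gamma_\pm$ are pinched. If the vertex belongs to just one of $\gamma',\gamma''$, the crossing is a self-crossing of a component of $\gamma_\pm^\flat$. The first case of \eqref{y} applies to both terms of $D^*$, and gives \eqref{SD}. If the vertex joins $\gamma'$ to $\gamma''$, then these contours are embedded and the crossing is between the two components of $\gamma_\pm^\flat$. The second term of $D^*$ contributes zero, and \eqref{SD} follows again.

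The oriented smoothing of $\gamma^\infty$ is $\gamma'\cup\gamma''$ with one component reversed. So
\[
D^*(\gamma^\infty)=Y_0(K^\infty)-v^{-2\ell}Y_0'Y_0'' .
\]
With this value, \eqref{SM} is \eqref{K1} multiplied by $v^{-1}-v$. On the contours of Lemma \ref{base} all the knots and links involved are trivial, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is contained in Theorem \ref{inv}. For the formula we first treat contours in $\partial\Omega_*$. We expand at $v=1$, as in the theory of finite type invariants \cite{BL}.

Suppose that $D-D^*$ and $M-M^*$ are divisible by $(v-1)^k$ on all contours where they are defined. This holds for $k=0$. Let $Z$ be either difference. By Proposition \ref{skein} and Lemma \ref{model}, $v^{-1}Z(\gamma_+)-vZ(\gamma_-)$ is divisible by $(v-1)^{k+1}$. Hence
\[
Z(\gamma_+)\equiv Z(\gamma_-)\pmod{(v-1)^{k+1}} .
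\]
Also $Z$ is constant along paths. By Lemmas \ref{connect}, \ref{base} and \ref{model}, it is divisible by $(v-1)^{k+1}$. A Laurent polynomial divisible by all powers of $v-1$ is zero. So $D=D^*$ and $M=M^*$.

Now let $\gamma\subset\partial\Omega$ be as in the theorem. Translate $\Omega$ so that it shares an interior point with $\Omega_*$. Interpolate linearly between the gauge functions of the two bodies about this point, and move $\gamma$ by radial projection. After a preliminary isotopy, the final curve is not contained in $B$. All the earlier boundaries are everywhere elliptic. So this is a path of contours, and Theorem \ref{inv} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
At $v=1$ the constant $1$ satisfies the axioms for $\Lambda$, so $Y_1$ vanishes there. Thus $M$ has a zero of order at least two at $v=1$. It follows that the numbers of bands of even and odd index are equal. If $M\neq0$, each number is at least two, because $v^a-v^b$ has only a simple zero when $a\neq b$.

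The second assertion follows by approximating the curve with regular ones and using Propositions \ref{limit} and \ref{ghost}. For the $(2,q)$ torus knot, $\ell=(q-1)/2$ and the knots $K',K'',K^\infty$ are trivial. So \eqref{K1} gives
\[
M_q=v^2M_{q-2}+(1-v^2)(v^{q-1}-v^{2q-2}),\qquad M_1=0,
\]
and the stated formula follows by induction.
\end{proof}

\appendix

\section{Analysis near a Crossing}\label{app}

In this appendix we prove Proposition \ref{noMob}. Suppose the ghost is a M\"obius band. After a reflection we may assume $\delta_i>0$. Fix a small $r_0$, and let $S_i$ be the component of $u_i^{-1}(B_{r_0})$ containing the ghost. It is a M\"obius band. Its boundary inside the ball lies on the lines $\delta_ie_3+\R e_1$ and $\R e_2$. All balls are centered at the origin, and $S_i\cap B_r$ denotes the preimage of $B_r$ in $S_i$.

\subsection{The intermediate scales}

\begin{lemma}\label{A1}
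Let $r_i\to0$ and $r_i/\delta_i\to\infty$. A subsequence of the rescaled surfaces $r_i^{-1}u_i(S_i)$ converges smoothly away from the origin, with multiplicity one, to two opposite quadrants of the $(x_1,x_2)$-plane.
\end{lemma}

\begin{proof}
Let $A_i(r)$ be the area of $S_i\cap B_r$. In \eqref{area} with $y=0$, the second line contributes nothing and the first contributes at most $2\delta_ir$. Hence $2A_i\leq rA_i'+2\delta_ir$, so $A_i(r)/r^2-2\delta_i/r$ is nondecreasing. By \eqref{corner} and \eqref{area},
\[
\lim_{r\to0}\lim_{i\to\infty}A_i(r)/r^2=\pi/2 .
\]
So a subsequence of the rescaled surfaces converges to an integral varifold $V$ with mass at most $\pi R^2/2$ in every $B_R$.

For almost every $r\gg\delta_i$, the curve $S_i\cap\partial B_r$ contains two arcs joining its four endpoints in pairs. Each has length at least $(\pi/2-o(1))r$. By the coarea formula the mass of $V$ in $B_R$ is exactly $\pi R^2/2$. Equality in the monotonicity formula shows that $V$ is a cone, whose link has mass $\pi$.

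The Hausdorff limits of the two arcs are continua in the link, joining the points $\pm e_1,\pm e_2$ in pairs. A connected subset of the unit sphere containing all four points has length greater than $\pi$. So the two continua are disjoint. Each has length at least $\pi/2$. Hence they are quarter circles, and they make up the link with multiplicity one. Allard's theorems and elliptic regularity give the smooth convergence.
\end{proof}

It follows that for every $\epsilon>0$ there are $R_0$ and $\rho_0$ with the following property. For large $i$, the set $S_i\cap(B_{\rho_0}\setminus B_{R_0\delta_i})$ consists of two graphs over sectors, with scale-invariant $C^2$ norm less than $\epsilon$. Between $\rho_0$ and $r_0$ the surfaces converge smoothly to the two sectors of the limit. Therefore $S_i\cap B_{R\delta_i}$ is a M\"obius band for each $R\geq R_0$ and large $i$.

\subsection{The scale of the crossing}

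Rescale by $\delta_i^{-1}$. Outside $B_{R_0}$ a subsequence converges smoothly to two minimal ends. Each is a graph over a quadrant, bounded by half-lines of $e_3+\R e_1$ and $\R e_2$. Its scale-invariant $C^2$ norm tends to zero at infinity.

\begin{lemma}\label{A2}
Both ends lie in the slab $\{x_4=0,\ 0\leq x_3\leq1\}$.
\end{lemma}

\begin{proof}
Let $h$ be one of the functions $x_4$, $-x_4$, $-x_3$, $x_3-1$. It is harmonic on the ends, nonpositive on the two lines, and $o(|x|)$. Use polar coordinates $(\varrho,\vartheta)$ on a quadrant, with $0\leq\vartheta\leq\pi/2$, and put
\[
\beta=\varrho\cos\tfrac32\big(\vartheta-\tfrac\pi4\big).
\]
This function is comparable to $\varrho$, and its flat Laplacian is $-\frac54\beta/\varrho^2$. So it is superharmonic on the ends outside a large ball.

Let $m(R)$ be the maximum of $\max(h,0)$ on the two arcs in $\partial B_R$. For large $R$, comparison with $m(R)+\epsilon\beta$, for every $\epsilon>0$, shows that $h\leq m(R)$ outside $B_R$. On the other hand $m$ is nondecreasing, by the maximum principle on the compact approximating surfaces. So $m$ is eventually constant. If this constant were positive, $h$ would have a positive interior maximum on an end. It would then be constant on that end, contrary to its boundary values.
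\end{proof}

\begin{proof}[Proof of Proposition \ref{noMob}]
Fix a large $R$. The boundaries of the rescaled M\"obius bands $S_i\cap B_{R\delta_i}$ converge to a piecewise smooth Jordan curve $\Gamma$. Its total curvature tends to $3\pi$ as $R\to\infty$, so we may assume that it is less than $4\pi$. By Lemma \ref{A2}, $\Gamma$ lies on the boundary of the three-dimensional convex body
\[
W=\bar B_R\cap\{x_4=0,\ 0\leq x_3\leq1\}.
\]
By Proposition \ref{limit}, a subsequence converges to a minimal surface $u$ spanning $\Gamma$. Its interior is embedded and unbranched, by \cite{EWW}. It is an immersion along the two segments, by the Hopf lemma for $x_3$. No ghost lies near the two arcs, because the surfaces are graphs there. So Proposition \ref{ghost} shows that there is no ghost, and $u$ is a M\"obius band.

The curve $\Gamma$ is not planar, so the interior of $u$ lies in the interior of $W$. Thus $u$ is a properly embedded M\"obius band in a three-ball. But a properly embedded surface in a three-ball is two-sided, hence orientable. This contradiction proves the proposition.
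\end{proof}

\end{document}
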